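\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, latexsym}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\F{\mathbb F}
\def\E{\mathbb E}
\def\a{\alpha}
\def\rk{\mathop{\rm rk}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{note}[theorem]{Remark}

\begin{document}

\begin{center}
\textbf{ON THE MULTIPLICATIVE RANK OF SUM SETS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{center}
    Annotation.
\end{center}

{\it \small
We prove that for any two sets $A,B$ of $n$ complex numbers the nonzero elements of $A+B$
generate a multiplicative group of rank $\gg n^{1/2}$, and that a single translate of $A$ or $B$
already has rank $\gg n^{1/4}$. The bounds coming from unit equations are logarithmic.
It follows that every real sum set $P=A+A$ satisfies $|PP|\gg|P|^{5/4}$, and that the Lenstra
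constant of a number field of degree $d$ is $O(d^2)$.
In positive characteristic the exponent $1/2$ is best possible.
}

\bigskip
\section{Introduction}
\bigskip

For finite sets $A,B\subset\C$ we write
$$A+B=\{a+b : a\in A,\ b\in B\}\,,\qquad AB=\{ab : a\in A,\ b\in B\}\,,$$
and $A^{(k)}$ for the product of $k$ copies of $A$.
The sum--product problem of Erd\H{o}s and Szemer\'edi \cite{ES} asks how much additive structure
a set with multiplicative structure can have.
For $A\subset\R$, Solymosi \cite{soly} showed that $\max\{|A+A|,|AA|\}\ge|A|^{4/3-o(1)}$.
Konyagin and Shkredov \cite{KS} were the first to pass the exponent $4/3$, and they also studied
sums of sets with small product set. Recent improvements are in \cite{Cu} and \cite{ZWZ},
the latter giving $135/101$. Over $\R$ the conjectured exponent $2$ is false \cite{BSSZ}.

The present paper does not improve the sum--product exponent. It treats the same question with
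multiplicative structure measured by rank. Let $\rk(D)$ be the largest number of multiplicatively
independent elements of $D\setminus\{0\}$. By Freiman's lemma, a set with small product set has small
rank. The converse is far from true, so a lower bound for the rank is a strong way to exclude
multiplicative structure.

The rank of a sum set has been studied since Erd\H{o}s and Tur\'an \cite{ET} proved that the pairwise
sums of $n$ positive integers have $\gg\log n$ prime factors in all.
Gy\H{o}ry, Stewart and Tijdeman \cite{GST} extended this to two sets. The following general
form is a consequence of the bound of Beukers and Schlickewei \cite{BS} for the equation $x+y=1$ in
a group of finite rank. Arguments of this kind were brought into sum--product theory
in \cite{RZ}, among other papers.

\begin{theorem}\label{t:old}
Let $A,B\subset\C$ and $|A|,|B|\ge n$. Then $\rk(A+B)\gg\log n$.
\end{theorem}
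Here and below the implied constants are absolute, and $n$ exceeds a sufficiently large absolute constant.

No bound for the unit equation can turn this into a power of $n$, because a group of rank $r$ may
contain $\exp(r^{1/2-o(1)})$ solutions \cite{EST}. Our main result is that the rank is nevertheless
polynomially large.

\begin{theorem}\label{t:main}
Let $A,B\subset\C$ and $|A|,|B|\ge n$. Then
$$\rk(A+B)\gg n^{1/2}\,.$$
\end{theorem}

A power of $n$ is attained even by one translate.

\begin{theorem}\label{t:pin}
Let $A,B\subset\C$ and $|A|,|B|\ge n$. Then either $\rk(a+B)\gg n^{1/4}$ for some $a\in A$,
or $\rk(A+b)\gg n^{1/4}$ for some $b\in B$.
\end{theorem}

Both theorems are deduced from Theorem \ref{t:cross} on cross ratios.
We list three consequences. The first concerns sets with small product set.
Shkredov \cite{Sh} proved that $|PP|\ge|P|^{13/12-o(1)}$ for a real difference set $P=A-A$.

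\begin{cor}\label{c:prod}
Let $A,B\subset\R$ and $|A|=|B|=n$.

{\rm (i)} If $D\subset\R\setminus\{0\}$ is finite, $|DD|\le K|D|$ and $A+B\subset D\cup\{0\}$, then $n\ll K^2$.
In particular, the set $P=A+B$ satisfies
$$|PP|\gg n^{1/2}|P|\ge|P|^{5/4}\,.$$

{\rm (ii)} There are an absolute constant $c>0$ and an element $a\in A$ such that for all $k\ge1$
$$|(A+B)^{(k)}|\ge(cn^{1/2}/k)^k\,,\qquad |(A+a)^{(k)}|\ge(cn^{1/4}/k)^k\,.$$
\end{cor}

The second replaces the logarithm by a square root in the balanced case of the theorems of
\cite{GST} and \cite{GSS}.

\begin{cor}\label{c:primes}
Let $A,B$ be finite sets of positive integers, $|A|,|B|\ge n$. Then each of the numbers
$\prod_{a\in A,\,b\in B}(a+b)$ and $\prod_{a\in A,\,b\in B}(ab+1)$ has $\gg n^{1/2}$ distinct prime factors.
\end{cor}

The third is about the {\it Lenstra constant} $M(F)$ of a number field $F$, that is, the largest size of a
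subset of $F$ all of whose nonzero differences are units. Let $F$ have degree $d$, discriminant $\Delta_F$
and $r_2$ complex places. Lenstra \cite{Len} observed that $M(F)\le2^d$, and proved that $F$ is Euclidean if
\begin{equation}\label{f:Len}
M(F)>\frac{d!}{d^d}\Big(\frac4\pi\Big)^{r_2}|\Delta_F|^{1/2}\,.
\end{equation}

\begin{cor}\label{c:Len}
One has $M(F)\ll d^2$. Consequently, only finitely many number fields satisfy {\rm(\ref{f:Len})}.
\end{cor}

The last assertion was known to us only under the generalized Riemann hypothesis \cite{Len}.

Let us indicate what is borrowed. We write logarithmic distances at every place through nested cells,
use random grids at the complex places, replace a large cell by its complement, and obtain
the additive identity (\ref{f:additive}) from the product formula. This construction, and the idea of
deducing a variance estimate from it, come from the proof of the weak pinned distance
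theorem \cite{OA}. We also recall that a square root bound for the number of primes dividing the sums of
{\it one} set of positive integers was announced in 2026 as a machine-found solution of
Erd\H{o}s problem 126, likewise by means of nested residue classes and positive semidefinite kernels.
We have not consulted that proof, and we claim no priority for that case.
For two sets, for general groups of finite rank, and for single translates, we know of no earlier
bound beyond the logarithmic one.

In our setting nothing is known about the differences inside $A$ or inside $B$, and a group of small
rank may involve arbitrarily many places. The first difficulty is met by keeping only the cells that
intersect both sets and by matching the two sets inside these cells. The second is met by Lemma \ref{l:Auer},
which lets the rank play the part of the number of places.

\bigskip
\section{Definitions and preliminary results}
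\bigskip

Let $Z,Y$ be disjoint subsets of a field $F$ with $|Z|=|Y|=n$, and put $X=Z\cup Y$.
The {\it cross ratios} of $Z$ and $Y$ are the numbers
$$[z,z';y,y']=\frac{(z-y)(z'-y')}{(z-y')(z'-y)}\,,\qquad z,z'\in Z,\quad y,y'\in Y\,.$$
For a real function $h$ on $Z\times Y$ put
$$h[z,z';y,y']=h(z,y)+h(z',y')-h(z,y')-h(z',y)\,.$$
A real function on a finite set is {\it balanced} if its values lie in $[-1,1]$ and have sum zero.
For balanced functions $\varphi$ on $Z$ and $\psi$ on $Y$ put
$$h(\varphi,\psi)=\sum_{z,y}\varphi(z)\psi(y)h(z,y)\,,\qquad \|h\|=\max_{\varphi,\psi}|h(\varphi,\psi)|\,.$$
Balanced functions form a polytope, so the maximum may be taken over a finite set of pairs
$(\varphi,\psi)$ that does not depend on $h$. All these quantities are unchanged when a function of the form
$f(z)+g(y)$ is added to $h$. Also $h(\varphi,\psi)=\sum_{z,y}\varphi(z)\psi(y)h[z,z';y,y']$ for any
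fixed $z',y'$. We write $\varphi(C)=\sum_{x\in C}\varphi(x)$, extending $\varphi$ by zero where necessary.

Suppose now that $F$ is a number field. For a place $v$ let $|\cdot|_v$ extend the usual real or $p$-adic
absolute value, and let $\omega_v=[F_v:\Q_v]/[F:\Q]$. Then
\begin{equation}\label{f:product}
\sum_v\omega_v\log|x|_v=0\quad(x\in F^*)\,,\qquad\sum_{v\mid\infty}\omega_v=1\,.
\end{equation}
At an infinite place we regard $F$ as a subfield of $\C$. For distinct $x,x'\in X$ put
$$k_v(x,x')=-\log|x-x'|_v\,.$$
Thus $k_v[z,z';y,y']=-\log|[z,z';y,y']|_v$, and $k_v=0$ for all but finitely many $v$.

The rank enters the proof only through the next lemma, which rests on the classical choice of an Auerbach basis.

\begin{lemma}\label{l:Auer}
Let $\Gamma\subset F^*$ be a group of rank at most $r$. Let $\mathcal L$ be a finite set of real linear
combinations of the functions $v\mapsto\log|\gamma|_v$, $\gamma\in\Gamma$. Then
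$$\sum_v\omega_v\max_{L\in\mathcal L}|L(v)|\le r\max_{L\in\mathcal L}\sum_v\omega_v|L(v)|\,.$$
\end{lemma}
{\bf Proof of the lemma.}
The span of $\mathcal L$ has dimension $s\le r$. Choose $L_1,\dots,L_s\in\mathcal L$ whose determinant, in some
fixed basis of the span, has the largest absolute value. By Cramer's rule every $L\in\mathcal L$
is a combination of $L_1,\dots,L_s$ with coefficients in $[-1,1]$. Hence
$\max_L|L(v)|\le\sum_i|L_i(v)|$ for every $v$, and it remains to sum over $v$.

\bigskip

A symmetric real function $d$ on the pairs of distinct points of $X$ is a {\it depth} if, for every $t\in\R$,
the relation ``$x=x'$ or $d(x,x')\ge t$'' is an equivalence. Its classes are the {\it classes of level $t$}.
At a finite place $k_v$ is a depth, and we put $d_v=k_v$.

At an infinite place we use a random depth, as in \cite{OA}. Choose $\xi\in[0,1)$ and a direction in $\C$
uniformly, and take a uniformly shifted grid of half-open squares of side $2^{\xi}$ in this direction.
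Subdividing it gives grids of sides $2^{\xi+j}$, $j<0$. To get the grids with $j>0$, repeatedly group the squares in
fours, choosing at random one of the four possible ways each time. The grids are nested,
and each of them is uniformly shifted. Let $e^{-d_v(x,x')}$ be the smallest side of a square that contains
both $x$ and $x'$. The classes of level $t$ are then cut out by a grid whose side lies in $(e^{-t}/2,e^{-t}]$.

\begin{lemma}\label{l:grid}
There is an absolute constant $\kappa$ such that for $v\mid\infty$ and distinct $x,x'\in X$
$$d_v\le k_v+\log\sqrt2\,,\qquad\E|d_v-k_v|\ll1\,,\qquad\E d_v=k_v+\kappa\,.$$
\end{lemma}
{\bf Proof of the lemma.}
The first inequality compares $|x-x'|$ with the diagonal of a square. A grid of side $l$ separates $x$ from $x'$
with probability at most $\sqrt2|x-x'|/l$. So $d_v<k_v-u$ with probability $O(e^{-u})$, which gives the
second inequality. Finally, let $l$ be the side of the grid of level $t$. The number $\log_2(e^{-t}/l)$ is uniform
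on $[0,1)$, and the direction and the shift are uniform. Therefore the probability that $d_v(x,x')\ge t$
depends only on $e^t|x-x'|$. It follows that the law of $d_v-k_v$ is the same for all pairs and places.

\bigskip

A family of sets is {\it laminar} if any two of its members are disjoint or nested.

\begin{lemma}\label{l:cells}
For every depth $d$ there are a laminar family of sets $C\subset X$ with $2\le|C|\le n$,
weights $w_C>0$, and a function $f$ on $X$ such that
\begin{equation}\label{f:cells}
d(x,x')=\sum_{C\ni x,x'}w_C+f(x)+f(x')\qquad(x\ne x')\,.
\end{equation}
\end{lemma}
{\bf Proof of the lemma.}
For a class $C$ with $2\le|C|<2n$, let $w_C$ be the length of the set of levels at which $C$ is a class.
Then $d(x,x')=\min d+\sum_{C\ni x,x'}w_C$. Replace each class with more than $n$ points by its complement $C'$,
keeping the weight and adding up the weights of equal sets. Since
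$$1_C(x)1_C(x')=1_{C'}(x)1_{C'}(x')+1-1_{C'}(x)-1_{C'}(x')\,,$$
we get (\ref{f:cells}). One-point sets do not contribute and are discarded.
The classes with more than $n$ points form a chain. A class with at most $n$ points lies either inside
such a class or inside its complement. So the new family is laminar.

\bigskip

We apply this construction to every $d_v$ and call the resulting sets {\it cells}. For a cell $C$ put
$$a_C=|C\cap Z|\,,\qquad b_C=|C\cap Y|\,.$$
The cell is {\it mixed} if $a_Cb_C>0$, and {\it pure} otherwise. Only mixed cells contribute to (\ref{f:cells})
for a pair in $Z\times Y$. Given a function $g$ of a cell, write
$$\langle g\rangle_v=\E\sum_{C\ {\rm mixed}}w_C\,g(C)\,,\qquad\langle g\rangle=\sum_v\omega_v\langle g\rangle_v\,,$$
where the expectation is over the grids when $v\mid\infty$. All expectations below are finite by Lemma \ref{l:grid}.
We shall compare the quantities
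$$S=\langle a_Cb_C\rangle\,,\qquad T=\langle a_C+b_C\rangle\,,\qquad I=\langle(a_C-b_C)^2\rangle\,,\qquad
\Phi=\sum_v\omega_v\|k_v\|\,.$$
Put also $D(x)=\langle1_C(x)\rangle$, so that $T=\sum_{x\in X}D(x)$, and
$$J_v=\E\sum_{C}w_C(a_C-b_C)^2\,,\qquad N_v(x,x')=\E\sum_{C\ni x,x'}w_C\quad(x\neq x')\,.$$
The last two sums run over all cells, mixed and pure.

By Lemmas \ref{l:grid} and \ref{l:cells}, the difference $k_v-N_v$ has the form $f_v(x)+f_v(x')$.
So the product formula (\ref{f:product}) gives a function $\a$ on $X$ with
\begin{equation}\label{f:additive}
\sum_v\omega_vN_v(x,x')=\a(x)+\a(x')\qquad(x\ne x')\,.
\end{equation}
Summing over $Z\times Y$, we find $\sum_{x\in X}\a(x)=S/n$. The left side of (\ref{f:additive}) is nonnegative.
Hence at most one value $\a(x_0)$ is negative, and then all other values are at least $|\a(x_0)|$. It follows that
\begin{equation}\label{f:alpha}
\sum_{x\in X}\max\{-\a(x),0\}\le S/n\,,\qquad\sum_{x\in X}|\a(x)|\le3S/n\,.
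\end{equation}

The last lemma of the section is the variance estimate.

\begin{lemma}\label{l:var}
One has $I\le T$ and $\sum_v\omega_vJ_v\le2T$. For every balanced function $\chi$ on $X$,
\begin{equation}\label{f:var}
\langle\chi(C)^2\rangle\le2T\,.
\end{equation}
\end{lemma}
{\bf Proof of the lemma.}
Let $p(x,x')\ge0$ be the contribution of the pure cells to the left side of (\ref{f:additive}), and let
$U=\sum_{x\ne x'}p(x,x')$. Since $\sum_x\chi(x)=0$, we have
$$\sum_{x\ne x'}\chi(x)\chi(x')(\a(x)+\a(x'))=-2\sum_x\chi(x)^2\a(x)\,.$$
Expanding the square and using (\ref{f:additive}), we obtain
\begin{equation}\label{f:expand}
\langle\chi(C)^2\rangle=\sum_x\chi(x)^2\big(D(x)-2\a(x)\big)-\sum_{x\ne x'}\chi(x)\chi(x')p(x,x')\,.
\end{equation}
Take first $\chi=1_Z-1_Y$. The function $p$ vanishes on $Z\times Y$, so (\ref{f:expand}) becomes
\begin{equation}\label{f:IU}
I+U=T-2S/n\,.
\end{equation}
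In particular $I\le T$. For a pure cell $(a_C-b_C)^2=|C|^2\le2|C|(|C|-1)$, whence
$\sum_v\omega_vJ_v\le I+2U\le2T$. For a general balanced $\chi$, formulas (\ref{f:expand}), (\ref{f:alpha}) and
(\ref{f:IU}) give $\langle\chi(C)^2\rangle\le T+2S/n+U\le2T$.

\bigskip
\section{The proof of the main results}
\bigskip

We prove the following statement, which contains Theorems \ref{t:main} and \ref{t:pin}.

\begin{theorem}\label{t:cross}
Let $Z,Y$ be disjoint sets of $n$ elements in a field of characteristic zero, and let $r,r_0$ be positive integers.
Suppose that all cross ratios $[z,z';y,y']$ lie in a group of rank at most $r$. Suppose also that, whenever
the pair $z,z'$ or the pair $y,y'$ is fixed, the corresponding cross ratios lie in a group of rank at most $r_0$. Then
$$n\ll r_0\,r\qquad\mbox{and}\qquad n\ll r_0^4\,.$$
\end{theorem}

We may assume that $X$ lies in a number field. Indeed, the finitely generated $\Q$-algebra generated
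by $X$ and the inverses of its nonzero differences has a homomorphism to $\overline\Q$. This homomorphism
is injective on $X$ and preserves multiplicative relations among the cross ratios. So it does not increase any of the ranks.

The proof consists of four lemmas. Call a mixed cell {\it ordinary} if $\max\{a_C,b_C\}\le3n/4$,
and {\it lopsided} otherwise. Since $a_C+b_C\le n$, a lopsided cell has $|a_C-b_C|>n/2$, and therefore
\begin{equation}\label{f:lop}
\min\{a_C,b_C\}\le(a_C-b_C)^2/n\,,\qquad a_Cb_C\le(a_C-b_C)^2\,.
\end{equation}

The first lemma shows that $T$ is much smaller than $S+n^2$ when $r_0$ is small.

\begin{lemma}\label{l:T}
One has $T\ll r_0S/n+n$.
\end{lemma}
{\bf Proof of the lemma.}
Put $m_C=\min\{a_C,b_C\}$. For a mixed cell $m_C\ge1$, so
$$a_C+b_C=2m_C+|a_C-b_C|\le\tfrac52m_C+\tfrac12(a_C-b_C)^2\,.$$
As $I\le T$, this gives $T\le5\langle m_C\rangle$. By (\ref{f:lop}), the lopsided cells contribute at most
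$I/n\le T/n$ to $\langle m_C\rangle$. Hence
\begin{equation}\label{f:TM}
T\le10M\,,\qquad M=\langle m_C\,1_{\{C\ {\rm ordinary}\}}\rangle\,.
\end{equation}

Fix a place $v$ and a realization $d$ of $d_v$. There is a bijection $\pi:Z\to Y$ such that every cell $C$
contains exactly $m_C$ of the pairs $\{z,\pi z\}$. To build it, go through the cells in order of increasing size,
and finally through $X$. In each of them match as many of the remaining points of $Z$ with remaining
points of $Y$ as possible. Laminarity shows that this has the stated property.
Let $W(z,y)$ be the total weight of the ordinary cells containing $z$ and $y$. Then
\begin{equation}\label{f:match}
\sum_{C\ {\rm ordinary}}w_Cm_C=\sum_{z\in Z}W(z,\pi z)\,.
\end{equation}

Suppose that $W(z,y)>0$, and let $B$ be the largest ordinary cell containing $z$ and $y$.
There are at least $n^2/16$ pairs $(z',y')\in Z\times Y$ with $z',y'\notin B$. For any such pair, (\ref{f:cells}) gives
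$$d[z,z';y,y']=\sum_Cw_C\big(1_C(z)-1_C(z')\big)\big(1_C(y)-1_C(y')\big)\ge W(z,y)\,.$$
Indeed, the cells inside $B$ contribute exactly $W(z,y)$. Any other cell contains $B$ or is disjoint
from $B$, and in both cases its term is nonnegative. Thus for all $z,y$
\begin{equation}\label{f:W}
W(z,y)\le\frac{16}{n^2}\sum_{z',y'}\max\{d[z,z';y,y'],0\}\,.
\end{equation}
At a finite place $d=k_v$. At an infinite place, by Lemma \ref{l:grid},
\begin{equation}\label{f:err}
d[z,z';y,y']\le k_v[z,z';y,y']+\log2+|d-k_v|(z,y')+|d-k_v|(z',y)\,.
\end{equation}
Put $y=\pi z$, sum over $z$ and average over $z',y'$. The total of the last three terms in (\ref{f:err})
does not depend on $\pi$, and its expectation is $O(n)$. So (\ref{f:match}) and (\ref{f:W}) imply
\begin{equation}\label{f:M}
M\le\frac{16}{n^2}\sum_{z',y'}\sum_v\omega_v\max_\pi\sum_z\big|k_v[z,z';\pi z,y']\big|+O(n)\,,
\end{equation}
where the maximum is over all bijections $\pi:Z\to Y$.

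Fix $z',y'$, put $\beta=|\a(z')|+|\a(y')|$, and let
$$H(z,y)=2\big(|\a(z)|+|\a(y)|+\beta\big)\,,\qquad L_{z,y}(v)=\frac{k_v[z,z';y,y']}{H(z,y)}\,.$$
We have $k_v[z,z';y,y']=N_v[z,z';y,y']$ and $N_v\ge0$. Hence (\ref{f:additive}) shows that
$\sum_v\omega_v|k_v[z,z';y,y']|\le H(z,y)$, that is, $\sum_v\omega_v|L_{z,y}(v)|\le1$.
(If $H(z,y)=0$, then the numerator vanishes for all $v$, and we put $L_{z,y}=0$.) Define
$$\mu_v(z)=\max_y|L_{z,y}(v)|\,,\qquad\mu_v(y)=\max_z|L_{z,y}(v)|\,.$$
Lemma \ref{l:Auer}, applied to the cross ratios with the fixed pair $z,z'$ or with the fixed pair $y,y'$, yields
$$\sum_v\omega_v\mu_v(x)\le r_0\qquad(x\in X)\,.$$
Further,
$$\big|k_v[z,z';y,y']\big|\le\min\{\mu_v(z),\mu_v(y)\}\,H(z,y)
\le2\mu_v(z)(|\a(z)|+\beta)+2\mu_v(y)|\a(y)|\,.$$
Since $\pi$ is a bijection, the sum over $v$ in (\ref{f:M}) is at most $2r_0(\sum_x|\a(x)|+n\beta)$.
The average of $n\beta$ over $z',y'$ is $\sum_x|\a(x)|$. By (\ref{f:alpha}) we get $M\ll r_0S/n+n$,
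and (\ref{f:TM}) completes the proof.

\bigskip

The next two lemmas bound $S$ and $n^2$ from above. They do not use the ranks.

\begin{lemma}\label{l:S}
One has $S\ll\Phi+T+n^2$.
\end{lemma}
{\bf Proof of the lemma.}
Fix $v$ and a realization $d$ of $d_v$. Let $S'$ and $S''$ be the sums of $w_Ca_Cb_C$ over the ordinary
and the lopsided cells, respectively. The maximal ordinary cells $B$ are pairwise disjoint.
Give them independent uniform signs $\varepsilon_B$. Let $\varepsilon(x)=\varepsilon_B$ for $x\in B$,
and $\varepsilon(x)=0$ if $x$ lies in none of them. Put $p_B=a_B/n$ and $q_B=b_B/n$. The functions
$$\varphi=\frac12\Big(\varepsilon-\sum_Bp_B\varepsilon_B\Big)\ \mbox{ on }Z\,,\qquad
\psi=\frac12\Big(\varepsilon-\sum_Bq_B\varepsilon_B\Big)\ \mbox{ on }Y$$
are balanced, and $d(\varphi,\psi)=\sum_Cw_C\varphi(C)\psi(C)$.
For an ordinary cell $C\subset B$, the average of $\varphi(C)\psi(C)$ over the signs is
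$$\frac{a_Cb_C}4\Big((1-p_B)(1-q_B)+\sum_{B'\ne B}p_{B'}q_{B'}\Big)\ge\frac{a_Cb_C}{64}\,.$$
For a lopsided cell $|\varphi(C)\psi(C)|\le a_Cb_C$. Hence $\|d\|\ge S'/64-S''$, that is,
$$S'+S''\le64\|d\|+65S''\,.$$
Now take expectations and sum over $v$. By (\ref{f:lop}), the terms $S''$ contribute at most $I\le T$.
At a finite place $\|d\|=\|k_v\|$. At an infinite place $\|d\|\le\|k_v\|+\sum_{z,y}|d-k_v|(z,y)$, and the
last sum has expectation $O(n^2)$. This gives the required bound.

\bigskip

\begin{lemma}\label{l:arch}
One has $n^2\ll\Phi+T$.
\end{lemma}
{\bf Proof of the lemma.}
By (\ref{f:product}) and Lemma \ref{l:var}, it suffices to show that $\|k_v\|+J_v\gg n^2$ at every infinite place.
Put $\rho=10^{-6}$ and $\eta=\rho^2/18$. Assume that $J_v<(\eta n)^2/10$. We prove that $\|k_v\|\gg n^2$.

Let $R$ be the least radius of a closed disc containing at least $n$ points of $X$. To simplify the notation,
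suppose that $R=1$. (In general all lengths below are multiplied by $R$, and all levels are shifted by $-\log R$.)
A unit disc is covered by at most $9\rho^{-2}$ discs of radius $\rho$. One of them contains at least $2\eta n$ points of $X$,
and we take its centre as the origin.

Call a class {\it uneven} if the numbers of its points in $Z$ and in $Y$ differ by at least $\eta n$.
Since $\eta n\ge2$, an uneven class has between $2$ and $2n-2$ points. In Lemma \ref{l:cells} it
therefore gives rise to a cell with the same value of $|a_C-b_C|$. Consequently
\begin{equation}\label{f:uneven}
\int_{\R}\Pr\{\mbox{some class of level $t$ is uneven}\}\,dt\le\frac{J_v}{(\eta n)^2}<\frac1{10}\,.
\end{equation}

Let $e^{-\tau}=60\rho$. Choose $t_1\in[\tau,\tau+1]$ and $t_2\in[0,1]$ uniformly and independently of the grids.
Let $Q_i$ be the square containing the origin in the grid of level $t_i$, and let $l_i$ be its side. Then
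$10\rho<l_1\le60\rho$ and $1/6<l_2\le1$. The square $Q_i$ contains the disc of radius $l_i/10$ about the origin
with probability $0.64$, so this holds for both $i$ with probability at least $0.28$.
By (\ref{f:uneven}), the probability that one of the two squares cuts out an uneven class is less than $0.2$.
So we can fix a realization in which both discs are contained in their squares and neither class is uneven. Put
$$Z_1=Z\cap Q_1\,,\qquad Y_1=Y\cap Q_1\,,\qquad Z_2=Z\setminus Q_2\,,\qquad Y_2=Y\setminus Q_2\,.$$
The square $Q_1$ contains at least $2\eta n$ points of $X$, so $|Z_1|,|Y_1|\ge\eta n/2$.
The square $Q_2$ lies in a disc of radius less than $1$, and thus contains fewer than $n$ points of $X$.
Hence $|Z_2|,|Y_2|\ge n/4$.

Let $z\in Z_1$, $y\in Y_1$, $z'\in Z_2$ and $y'\in Y_2$. Then $|z|,|y|\le85\rho$ and $|z'|,|y'|\ge1/60$. Therefore
$$\big|[z,z';y,y']\big|\le\frac{170\rho\,(|z'|+|y'|)}{|z'||y'|/4}\le680\rho\cdot120<e^{-1}\,,$$
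that is, $k_v[z,z';y,y']\ge1$. Take the balanced functions
$$\varphi=\frac{|Z_2|1_{Z_1}-|Z_1|1_{Z_2}}n\,,\qquad\psi=\frac{|Y_2|1_{Y_1}-|Y_1|1_{Y_2}}n\,.$$
The number $n^2k_v(\varphi,\psi)$ is the sum of $k_v[z,z';y,y']$ over all the quadruples just considered.
Thus $\|k_v\|\ge|Z_1||Z_2||Y_1||Y_2|/n^2\gg n^2$, as claimed.

\bigskip

The last lemma returns from $\Phi$ to $T$.

\begin{lemma}\label{l:Phi}
One has $\Phi\le2rT$ and $\Phi\le2r_0n^{1/2}\,T$.
\end{lemma}
{\bf Proof of the lemma.}
Let $\varphi$ on $Z$ and $\psi$ on $Y$ be balanced. Then
$k_v(\varphi,\psi)=N_v(\varphi,\psi)=\langle\varphi(C)\psi(C)\rangle_v$.
By the Cauchy--Schwarz inequality and (\ref{f:var}),
$$\sum_v\omega_v|k_v(\varphi,\psi)|\le\langle\varphi(C)^2\rangle^{1/2}\langle\psi(C)^2\rangle^{1/2}\le2T\,.$$
As a function of $v$, the quantity $k_v(\varphi,\psi)$ is a linear combination of logarithms of cross ratios.
So Lemma \ref{l:Auer} gives the first inequality.

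For the second, let $z_0\in Z$ minimize $D$ on $Z$, and put
$$L_{z,\psi}(v)=\sum_y\psi(y)\big(k_v(z,y)-k_v(z_0,y)\big)=\big\langle(1_C(z)-1_C(z_0))\,\psi(C)\big\rangle_v\,.$$
Since $k_v(\varphi,\psi)=\sum_z\varphi(z)L_{z,\psi}(v)$, we have $\|k_v\|\le\sum_z\max_\psi|L_{z,\psi}(v)|$.
Using (\ref{f:var}) again, we get
$$\sum_v\omega_v|L_{z,\psi}(v)|\le\big(D(z)+D(z_0)\big)^{1/2}(2T)^{1/2}\le2\big(D(z)T\big)^{1/2}\,.$$
The functions $L_{z,\psi}$ involve only the cross ratios with the fixed pair $z,z_0$. By Lemma \ref{l:Auer},
$$\Phi\le2r_0T^{1/2}\sum_{z\in Z}D(z)^{1/2}\le2r_0n^{1/2}\,T\,.$$

\bigskip

\noindent{\bf Proof of Theorem \ref{t:cross}.}
Let $\lambda$ be either $r$ or $r_0n^{1/2}$. Lemmas \ref{l:S}, \ref{l:arch} and \ref{l:Phi} give
$$S+n^2\ll\Phi+T\ll\lambda T\,.$$
In particular $T>0$. By Lemma \ref{l:T},
$$T\ll\frac{r_0(S+n^2)}n\ll\frac{r_0\lambda}n\,T\,.$$
Hence $n\ll r_0\lambda$. The two choices of $\lambda$ give the two assertions.

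\bigskip

\noindent{\bf Proof of Theorems \ref{t:main} and \ref{t:pin}.}
Choose disjoint sets $Z\subset A$ and $Y\subset-B$ of size $\lfloor n/2\rfloor$. All differences $z-y$ are nonzero
elements of $A+B$. So Theorem \ref{t:cross} applies with $r=r_0=\rk(A+B)+1$, which proves Theorem \ref{t:main}.

Now let $s$ be the largest of the numbers $\rk(a+B)$, $a\in A$, and $\rk(A+b)$, $b\in B$.
The cross ratios with a fixed pair $z,z'$ lie in the group generated by $z-Y$ and $z'-Y$, and similarly for a fixed pair
$y,y'$. So we may take $r_0=2s+1$, and the bound $n\ll r_0^4$ proves Theorem \ref{t:pin}.

\bigskip

\noindent{\bf Proof of Corollary \ref{c:prod}.}
Let $G=\{\log|x|:x\in D\}$. Then $|G|\ge|D|/2$ and $|G+G|\le|DD|\le2K|G|$.
Let $\delta$ be the affine dimension of $G$ over $\Q$. Freiman's lemma \cite[Lemma 5.13]{TV} states that
$|G+G|\ge(\delta+1)|G|-\delta(\delta+1)/2$. Since $|G|\ge\delta+1$, the right side is at least $(\delta+2)|G|/2$.
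Hence $\rk(D)\le\delta+1\le4K$, and Theorem \ref{t:main} gives $n\ll K^2$.
Taking $D=P\setminus\{0\}$ and using $|P|\le n^2$, we get the rest of (i).

A set of rank $s$ has at least $\binom{s+k-1}{k}\ge(s/k)^k$ products of length $k$.
So (ii) follows from Theorem \ref{t:main} and from Theorem \ref{t:pin} applied to the pair $A,A$.

\bigskip

\noindent{\bf Proof of Corollary \ref{c:primes}.}
The rank of a set of positive integers is at most the number of primes dividing its elements.
This settles the first product. For the second, take $n$-element sets $Z\subset A$ and $Y\subset\{-1/b:b\in B\}$.
Their cross ratios have the form
$$\frac{(ab+1)(a'b'+1)}{(ab'+1)(a'b+1)}\,,$$
and Theorem \ref{t:cross} applies.

\bigskip

\noindent{\bf Proof of Corollary \ref{c:Len}.}
In a set of $M(F)$ elements with unit differences, take two disjoint subsets of size $\lfloor M(F)/2\rfloor$.
Their cross ratios are units, and the unit group has rank less than $d$. By Theorem \ref{t:cross}, $M(F)\ll d^2$.

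By Odlyzko's unconditional bound \cite{Od}, $|\Delta_F|\ge22^d$ for all sufficiently large $d$.
Since $d!\ge(d/e)^d$, the right side of (\ref{f:Len}) is then at least $(\sqrt{22}/e)^d>1.7^d$. So (\ref{f:Len})
forces $d$ to be bounded. It then bounds $|\Delta_F|$ as well, and Hermite's theorem finishes the proof.

\bigskip

Finally we show that in positive characteristic the same argument gives the correct order of magnitude.

\begin{proposition}\label{p:charp}
Let $Z,Y$ be disjoint sets of $n$ elements in a field of characteristic $p$. Suppose that their cross ratios
are not all algebraic over $\F_p$. Then the cross ratios generate a group of rank $\gg n^{1/2}$.
This is best possible up to a constant factor.
\end{proposition}
{\bf Proof of the proposition.}
Let $r\ge1$ be the rank, and let $F=\F_p(X)$. Take as places the prime divisors $v$ of a normal projective
model of $F$. Put $|x|_v=e^{-{\rm ord}_vx}$, and let $\omega_v$ be the degree of $v$ in a fixed projective embedding.
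The product formula holds, and there are no infinite places. The terms $n$ and $n^2$ in Lemmas \ref{l:T} and \ref{l:S}
came only from the infinite places. So the proofs of these lemmas and of Lemma \ref{l:Phi} give
$$T\ll rS/n\,,\qquad S\ll\Phi+T\ll rT\,.$$
If $T=0$, there are no mixed cells. Then every cross ratio has neither zeros nor poles, and hence is algebraic over $\F_p$.
Thus $T>0$, and $n\ll r^2$.

For sharpness, split the $q^2$ polynomials $at+b\in\F_q[t]$ into two sets of size $\lfloor q^2/2\rfloor$, where $q$ is a large power
of $p$. Every difference is a constant or a constant multiple of some $t-c$, so the rank is at most $q$.
Not all cross ratios are constant. Otherwise, for fixed $z\ne z'$ and $y'$, the injective function $y\mapsto[z,z';y,y']$
would take at most $q$ values on $Y$.

\begin{note}
An arithmetic progression shows that in characteristic zero $\rk(A+A)$ can be as small as $O(n/\log n)$.
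We expect that the exponents in Theorems \ref{t:main} and \ref{t:pin} can both be raised to $1-o(1)$, but we have not proved this.
By Proposition \ref{p:charp}, passing $1/2$ requires an argument that uses the characteristic.
\end{note}

\end{document}
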